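\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\Lt}{\widetilde{\Lambda}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title[Linear hyperbolic Kazhdan groups and geometric property (T)]{Linear hyperbolic Kazhdan groups, and geometric property (T) inside finitely generated groups}
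\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated group into which an expander with geometric property (T) embeds weakly. The expander is a box space of a Kazhdan group, and the multiplicity of the embedding can be made to grow as slowly as one wishes. This answers, for weak embeddings, a question that comes from the Baum--Connes conjecture. The main step is the construction of infinite hyperbolic groups with property (T) that are linear over a field of positive characteristic. They are fundamental groups of negatively curved triangles of finite groups. To our knowledge they are the first residually finite infinite hyperbolic Kazhdan groups that are not commensurable with lattices in Lie groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction and main results}

Two phenomena mark the limits of the Baum--Connes conjecture. Property (T) creates Kazhdan projections in full crossed products, and expanders create ghost projections in reduced ones \cite{HLS}. In the categorical treatment of \'etale groupoids by B\"onicke and Proietti \cite{BP}, the positive results rest on a-T-menability or on strong amenability at infinity, and each of these hypotheses rules out one of the two.

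For general \'etale groupoids the two phenomena can coincide. A \emph{box space} of a finitely generated group $\Lambda$ is the sequence of Cayley graphs of $\Lambda/N_k$, where the $N_k$ are nested normal subgroups of finite index with trivial intersection. If $\Lambda$ is infinite and has property (T), a box space is an expander whose spectral gap survives in every representation of its coarse groupoid. Willett and Yu call this \emph{geometric property (T)} \cite{WY2,WYT}.

The published constructions of groups containing expanders \cite{Gro,AD,Cou,Osa} all begin with graphs of large girth. Such graphs are a-T-menable at infinity and never have geometric property (T) \cite{WY2}. This is why changing the crossed product repairs some of the counterexamples built from them \cite{BGW}. The recent irrational-trace counterexample to the reduced conjecture \cite{OA1} is also built on a graphical small cancellation group, see \cite{AFS}. Baum, Guentner and Willett ask whether an expander with geometric property (T) can be embedded in a group \cite[Section 8]{BGW}. We show that it can, in the weak sense of Gromov's original construction.

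\begin{theoremA}\label{thm:A}
There is an infinite residually finite Kazhdan group $\Lambda$ with the following property. For every function $\psi\colon\N\to[1,\infty)$ tending to infinity, there are a box space $(X_k)$ of $\Lambda$, a finitely generated group $\Gamma$, and $1$-Lipschitz maps $f_k\colon X_k\to\Gamma$ whose fibres have at most $\psi(|X_k|)$ points. The group $\Gamma$ is a direct limit of hyperbolic groups.
\end{theoremA}

A weak embedding only requires fibres of size $o(|X_k|)$. We do not obtain bounded fibres, so the question for coarse embeddings is not settled here.

Gromov's method labels the edges of a graph independently at random and declares all cycles to be relations. Two things prevent its use for a box space. (\textbf{a}) The graphs must look hyperbolic up to the logarithm of their size, so $\Lambda$ should be hyperbolic, Kazhdan, and residually finite in a quantitative way. (\textbf{b}) The relations of $\Lambda$ give short cycles everywhere, and independent labels on these make the group collapse. The labels must satisfy rigid local constraints and still behave independently along geodesics. Matrix coefficients of a representation in positive characteristic turn out to do this. The group we need is provided by our second theorem.

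\begin{theoremA}\label{thm:B}
Let $p$ be an odd prime, $g\in\N$ and $\varepsilon>0$. There are a power $q$ of $p$, a prime $r$, and a triangle of finite groups with trivial face group, cyclic edge groups of order $q+1$ and vertex groups $\PGL_2(\F_{q^r})$, whose fundamental group $\Lambda$ has the following properties.
\begin{enumerate}
\item The vertex links have girth at least $g$ and normalized second eigenvalue at most $\varepsilon$.
\item $\Lambda$ is infinite, hyperbolic, and has property (T).
\item $\Lambda$ is linear over a field of characteristic $p$.
\item There is $C$ such that, for every $n\geq1$, the ball of radius $n$ in $\Lambda$ injects into a quotient of order at most $e^{Cn}$.
\end{enumerate}
\end{theoremA}

Wise proved residual finiteness for negatively curved polygons of finite groups with at least four sides, under a condition on the angles \cite{Wis}. Kapovich proved linearity for certain polygons with an even number of sides \cite{Kap}. Triangles are different because they can have property (T), as in the examples of Lubotzky, Manning and Wilton \cite{LMW}, and then cubulation is unavailable. Caprace, Conder, Kaluba and Witzel found hyperbolic Kazhdan triangle groups with many finite simple quotients \cite{CCKW}, but did not prove them residually finite. As far as we know, the only infinite hyperbolic Kazhdan groups known to be residually finite were those commensurable with uniform lattices in $\mathrm{Sp}(n,1)$ or $F_4^{-20}$. By superrigidity these are not linear in positive characteristic. Residual finiteness cannot be expected for general reasons, since a hyperbolic group without it has been announced \cite{OA2}.

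The representation in Theorem \ref{thm:B} is built from a finite automaton with a two-dimensional Clifford module at each state. A geodesic word has a single reading of largest weight, and that reading contributes an invertible $2\times2$ matrix. The edge groups are non-split tori, and this is what makes the matrix invertible.

Several ideas are borrowed. Proving faithfulness through leading terms goes back to Magnus, and to Shalen \cite{Sha} for amalgams. The algebra acting in our representation is close to the deformed Coxeter algebras of \cite{ER}. Our links are relatives of Morgenstern's graphs \cite{Mor}, and we bound their spectrum by the multiplicity method of \cite{SX}. Passing from linearity to logarithmic girth follows Margulis \cite{Mar}. Algebraic codes on high-dimensional expanders appear in \cite{DLZ}. The induction in Section \ref{sec:random} is modelled on \cite{Gro,AD}, with Dehn filling \cite{Osi} in place of quantitative small cancellation.

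Section \ref{sec:prelim} collects the results we quote and studies the vertex groups. Section \ref{sec:rep} constructs the representation and proves Theorem \ref{thm:B}. Section \ref{sec:labels} introduces the labellings and the hyperbolic group in which they take values. Theorem \ref{thm:A} is proved in Section \ref{sec:random}. Section \ref{sec:app} gives applications to Roe algebras and to high-dimensional expanders.

\section{Preliminaries}\label{sec:prelim}

\subsection{Results from the literature}

A family of subgroups $H_1,\dots,H_k$ of a group is \emph{almost malnormal} if $H_a\cap gH_bg^{-1}$ is finite unless $a=b$ and $g\in H_a$. We use the following facts.

\begin{itemize}
\item[(F1)] \cite{DJ,EJ} Let a group be generated by finite subgroups $U_1,U_2,U_3$, and let $P_i$ denote averaging over $U_i$. Suppose that, for $i\neq j$, we have $\|P_iP_j\|\leq\varepsilon<1/2$ in every unitary representation of $\langle U_i,U_j\rangle$ without invariant vectors. Then the group has property (T).

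\item[(F2)] \cite[Section 2]{Gru} Let $Y$ be a finite connected graph with a family of connected subgraphs, called \emph{relators}. Let $G$ be the quotient of $\pi_1(Y)$ by all loops in relators. A \emph{piece} is a reduced path lying in two distinct relators. Suppose no cycle in a relator is a concatenation of fewer than six pieces. Then every closed path that is trivial in $G$ bounds a van Kampen diagram whose faces are simple cycles in relators and whose interior arcs are pieces.

\item[(F3)] \cite[Chapter 3]{CDP} For $c>0$ there is $M\geq1$ as follows. Let $\phi$ be a $1$-Lipschitz path in a $1$-hyperbolic geodesic space, with $d(\phi(s),\phi(t))\geq c|s-t|-3$ whenever $|s-t|\leq M$. Then $d(\phi(s),\phi(t))\geq|s-t|/M-M$ for all $s,t$, and $\phi$ is within Hausdorff distance $M$ of any geodesic with the same ends.

\item[(F4)] \cite[Theorem 7.11]{Bow}, \cite[Theorem 1.1]{Osi} Let $H_1,\dots,H_k,N$ be an almost malnormal family of quasiconvex subgroups of a hyperbolic group $G$, and let $\Omega\subseteq G$ be finite. There is a finite subset of $N\smallsetminus\{1\}$ such that the following holds for every $N'\lhd N$ of finite index avoiding it. The group $G/\langle\!\langle N'\rangle\!\rangle$ is hyperbolic, $\Omega$ and $N/N'$ inject into it, and $H_1,\dots,H_k$ embed in it as an almost malnormal family of quasiconvex subgroups.

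\item[(F5)] \cite{AO} Let $g_1,\dots,g_{n-1}$ be a basis of a free group acting on a set $Z$ with amenable stabilizers. Then $\frac1n(1+g_1+\dots+g_{n-1})$ has norm at most $2/\sqrt n$ on $\ell^2(Z)$. (This representation is weakly contained in the regular one.)
\end{itemize}

\subsection{The triangle of groups}

Let $q$ be odd, $\F=\F_q$, and let $\nu\in\F$ be a non-square. Let $r\geq11$ be prime, $K=\F_{q^r}$, and $\tau\in K\smallsetminus\F$. We write $\sigma$ for the $q$-th power map and put $\tau_\beta=\sigma^\beta(\tau)$.

The indices $1,2,3$ are called \emph{colours}. For a colour $i$ let $E_i=\F[x_i]/(x_i^2-\nu)$, which is a field. For $S=\{i,j\}$ let $A_S=E_i*_\F E_j$ be the free product of algebras. It has a basis of monomials $x_\omega=x_{c_e}\cdots x_{c_1}$, where $\omega=c_1\dots c_e$ runs over the alternating words in $S$. The element $z=(x_ix_j+x_jx_i)/2$ is central, and $A_S$ is free over $\F[z]$ on $1,x_i,x_j,x_ix_j$. In this basis the coefficients of $x_\omega$ have degree at most $|\omega|/2$. There is a matrix model
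\begin{equation}\label{eq:model}
x_i=\sqrt\nu\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
x_j=\frac1{\sqrt\nu}\begin{pmatrix}z&\nu+z\\ \nu-z&-z\end{pmatrix},
\end{equation}
whose determinant is the reduced norm $\Nrd\colon A_S\to\F[z]$. This is a quadratic form whose coefficients have degree at most one in $z$.

Let $\Ab_S$ be the quotient of $A_S$ by the minimal polynomial of $\tau$, evaluated at $z$. It is a quaternion algebra over $K$, and we identify it with $M_2(K)$ so that $z=\tau$. Put
\[
\Ut_S=\{a\in\Ab_S\mid \Nrd a\in\F^\times\},\qquad U_S=\Ut_S/\F^\times,\qquad U_i=E_i^\times/\F^\times .
\]
The group $U_i$ is cyclic of order $q+1$, and $U_S\cong\PGL_2(K)$ because $r$ is odd.

\begin{defi}
The group $\Lt$ is the colimit of the triangle with face group $\F^\times$, edge groups $E_i^\times$ and vertex groups $\Ut_S$. The group $\Lambda=\Lt/\F^\times$ is the colimit of the $U_i$ and $U_S$.
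\end{defi}

The nontrivial elements of $U_i$ are represented by the \emph{letters} $a+x_i$ with $a\in\F$. Lengths in $U_S$ and in $\Lambda$ refer to these generators. A word is \emph{reduced} if adjacent letters have different colours. The \emph{colour word} of a product $s_n\cdots s_1$ lists the colours of $s_1,\dots,s_n$ in this order.

\begin{lemm}\label{lem:girth}
Let $u\in A_S$ be a reduced word with $n\geq1$ letters of colour $j$. In the model \eqref{eq:model} all four entries of $u$ have degree exactly $n$ in $z$. A nonempty reduced word that is trivial in $U_S$ has at least $r$ letters of each colour.
\end{lemm}
\begin{proof}
The coefficient of $z$ in $a+x_j$ is a multiple of $(1,-1)^T(1,1)$. We have $(1,1)(a+x_i)(1,-1)^T=2\sqrt\nu\neq0$, and $a+x_i$ is an invertible diagonal matrix. This gives the first claim. The second follows because $\tau$ has degree $r$ over $\F(\sqrt\nu)$.
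\end{proof}

Let $\omega=c_1\dots c_e$ be alternating in $S$, with $3\leq e\leq6$. Let $h,h'\in S$ be the colours with $h\neq c_1$ and $h'\neq c_e$. Denote by $F_\omega\subseteq A_S$ the span of the monomials of length at most $e$ other than $x_\omega$. It satisfies $E_{h'}F_\omega E_h=F_\omega$.

\begin{lemm}\label{lem:aniso}
Let $u\in A_S$ be a word that is geodesic in $U_S$ and whose colour word contains $\omega$ as a subsequence. Let $P=\prod(z-\tau_\beta)$, where $\beta$ runs over five consecutive integers. Then $u\notin F_\omega\otimes\Kb+P\cdot(A_S\otimes\Kb)$.
\end{lemm}
\begin{proof}
Suppose $u\equiv a$ modulo $P$ with $a\in F_\omega\otimes\Kb$. Applying $\sigma$ to the scalars gives $u\equiv\sigma(a)$ modulo $\sigma(P)$. Hence $a-\sigma(a)$ is divisible by a polynomial of degree four in $z$. Its coefficients have degree at most three, so $a=\sigma(a)\in F_\omega$. It follows that $a=u$ in $\Ab_S$.

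Now $\Nrd a$ has degree at most $7<r$ and takes a value in $\F^\times$ at $\tau$. So it is constant, and $a$ is a unit of $A_S$. Units in a free product of fields are products of elements of the factors \cite{Coh}, so $a$ is a scalar multiple of a reduced word. Since $a\in F_\omega$, that word has length at most $e$ and its colour word is not $\omega$. As $u$ is geodesic, both words have length $e$ and $u$ has colour word $\omega$. Two different reduced words of length at most six therefore agree in $U_S$, which contradicts Lemma \ref{lem:girth}.
\end{proof}

\subsection{Expansion of the links}

\begin{lemm}\label{lem:gap}
Fix $r$ and $0<\varepsilon<1$. For all large $q$ and all $\tau$, we have $\|P_iP_j\|\leq\varepsilon$ in every unitary representation of $U_S$ without invariant vectors. In particular $U_i$ and $U_j$ generate $U_S$.
\end{lemm}
\begin{proof}
It suffices to treat an irreducible representation $\pi$. The sign character of $\PGL_2(K)$ is nontrivial on $U_i$, because non-squares of $\F$ remain non-squares in $K$. So we may assume $\dim\pi\geq q^r-1$.

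We have $\Ab_S\otimes_\F\Kb=M_2(\Kb)^r$, and $E_i,E_j$ define one-dimensional tori $T_i,T_j$ in $\PGL_2^r$. The closures of $(T_iT_j)^k$ are irreducible and increasing, so for $k=3r$ the closure is a subgroup. Its Lie algebra contains $x_i$ and $x_j$. By the identity $[x_i,[x_i,x_j]]=4(\nu x_j-zx_i)$ and its mirror image, it contains all $z^kx_i$ and $z^kx_j$. Since $z$ has $r$ distinct eigenvalues, the Lie algebra is $\mathfrak{sl}_2^r$. Hence the map
\[
(a_1,\dots,a_{6r})\longmapsto(a_1+x_i)(a_2+x_j)\cdots(a_{6r}+x_j)\in\PGL_2^r
\]
is dominant. Outside a proper closed subset its fibres have dimension $3r$. The map is given by polynomials of degree bounded in terms of $r$, so this subset and the fibres can be taken of bounded degree too. A variety of bounded degree and dimension $k$ has $O(q^k)$ points with coordinates in $\F$.

Let $\mu$ be the law of a product of $6r$ independent uniform elements taken alternately from $U_i$ and $U_j$. By the above, $\mu=\mu_1+\mu_2$ with $\mu_1,\mu_2\geq0$, $\|\mu_1\|_\infty=O(q^{-3r})$ and $\|\mu_2\|_1=O(q^{-1})$. The Plancherel formula gives
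\[
\|\pi(\mu_1)\|^2\leq|U_S|\,\|\mu_1\|_2^2/\dim\pi=O(q^{-r}).
\]
Therefore $\|P_iP_j\|^{6r-1}=\|\pi(\mu)\|=O(q^{-1})$.
\end{proof}

\subsection{The local code}

In Section \ref{sec:rep} we construct a finite graph that does not depend on $q,r,\tau$. Let $b$ be its number of vertices, and put
\[
d=32,\qquad D=(2b+2)^d,\qquad B_s=(s-1)(b+1)+\{1,\dots,b+1\}\quad(1\leq s\leq d).
\]
From now on $r\geq100D$. The \emph{local code} $\mathcal Z_S$ is the $K$-span of the $\F$-multilinear maps $\Ab_S^{\,d}\to K$ of the form
\[
(a_1,\dots,a_d)\longmapsto\prod_{s=1}^d\sigma^{\beta_s}(\text{an entry of }a_s),\qquad\beta_s\in B_s .
\]
It is invariant under left translation. It is used only for Theorem \ref{thm:A}.

\begin{lemm}\label{lem:mds}
For all large $q$ one can choose $\tau$ so that the following holds. Let $u_1U_i,\dots,u_DU_i$ be consecutive vertices of colour $i$ on a reduced path in the coset graph of $(U_S;U_i,U_j)$. If $\zeta\in\mathcal Z_S$ vanishes on $(u_tE_i)^d$ for every $t$, then $\zeta=0$.
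\end{lemm}
\begin{proof}
After a translation, the $u_t$ are prefixes of one reduced word, and $u_t$ has exactly $t$ letters of colour $j$. Extend this word to $u_{D+1}$. Write $a(\zeta_0)$ for the matrix of $a\in A_S$ in \eqref{eq:model} at $z=\zeta_0$. After extending scalars, $\zeta$ is a linear functional applied to $(\bigotimes_sa_s(\tau_{\beta_s}))_\beta$, where $\beta\in\prod_sB_s$. The algebra $E_i\otimes\Kb$ consists of the diagonal matrices. It is therefore enough to show, for every choice of standard basis vectors $e_1,\dots,e_d\in\Kb^2$, that the $D$ vectors
\[
\Bigl(\,\bigotimes_su_t\bigl(T^{q^{\beta_s}}\bigr)e_s\Bigr)_\beta\ \in\ \bigoplus_\beta(\Kb^2)^{\otimes d}\qquad(1\leq t\leq D)
\]
form a basis at $T=\tau$. Let $\Delta(T)$ be their determinant.

We claim that $\Delta\neq0$. By Lemma \ref{lem:girth}, the first coordinate of $u_te_s$ has degree $t$ in $z$, and that of $u_{D+1}^{-1}u_te_s$ has degree $D+1-t$. Apply all tensor products of these two functionals. We get a $D\times D$ matrix whose entry in row $t$ has degree $t\sum_s\pm q^{\beta_s}$, plus a constant depending on the column. The slopes $\sum_s\pm q^{\beta_s}$ are distinct, since $q\geq3$ and the sets $B_s$ are disjoint. By the rearrangement inequality the determinant of this matrix has a unique term of largest degree. This proves the claim.

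There are $O(q^{2D})$ polynomials $\Delta$, each of degree $O(q^{d(b+1)})$. Since $r>2D+d(b+1)$, some $\tau\in K\smallsetminus\F$ is a root of none of them.
\end{proof}

We fix $r$, then $q$ and $\tau$, so that Lemma \ref{lem:mds} holds and Lemma \ref{lem:gap} holds with some $\varepsilon<1/2$. Let $\delta$ be the diameter of $U_S$.

\section{The linear representation}\label{sec:rep}

\subsection{Colour words}

Let $w$ be a reduced colour word. A \emph{block} is a segment with at most two colours. Let $\kappa(w)$ be the least number of blocks into which $w$ can be factored. It does not increase on passing to a subsequence.

The greedy factorizations from the left and from the right are both optimal. We call the first letters of the left-greedy blocks \emph{left openers}, and the last letters of the right-greedy blocks \emph{right openers}. Let the $t$-th blocks of these two factorizations end at positions $\lambda_t$ and $\mu_t$ respectively. The $t$-th block of any optimal factorization ends between $\mu_t$ and $\lambda_t$. So the positions that lie in the $t$-th block of every optimal factorization form the segment $(\lambda_{t-1},\mu_t]$. This possibly empty segment is the $t$-th \emph{core}.

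\begin{lemm}\label{lem:cores}
\begin{enumerate}
\item The nonempty cores are exactly the blocks that begin at a left opener and end at a right opener.
\item A maximal block with at least two letters contains exactly one left opener, which is one of its first two letters. The symmetric statement holds for right openers.
\item If $w'$ is a reduced subsequence of $w$ with $\kappa(w')=\kappa(w)$, then the $t$-th core of $w'$ lies in that of $w$.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Let $(\lambda_{t-1},\mu_{t'}]$ be a nonempty block. Then $t'\geq t$ because $\mu_{t-1}\leq\lambda_{t-1}$. Also $w$ factors into $(t-1)+1+(\kappa(w)-t')$ blocks, so $t'\leq t$.

(2) If the first letter is not an opener, its greedy block contains the third colour, so the second letter is an opener. In both cases the greedy block then continues to the end of the maximal block.

(3) Every optimal factorization of $w$ induces an optimal factorization of $w'$.
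\end{proof}

A core is \emph{long} if it has at least three letters. The maximal block containing it is a \emph{long run}. By the lemma, a long run exceeds its core by at most one letter at each end, and every maximal block with at least five letters is a long run. Two long runs share at most one letter, and that letter lies in neither core. Removing its shared letters from a long run gives a \emph{trimmed run}. A letter in no long run is \emph{free}.

Let $L$ be the set of nonempty reduced words whose cores have at most four letters and whose long runs are disjoint. Blocks of such words have at most six letters. Number the alternating words of length at most six by distinct positive integers. The \emph{weight} of $w\in L$ is the vector
\[
\bigl(\kappa(w),\ \#\{\text{long runs}\},\ \#\{\text{free letters}\},\ \text{sum of the numbers of the long runs}\bigr)
\]
in $\Z^4$, ordered lexicographically. Its first three entries make sense for all reduced words.

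\begin{lemm}\label{lem:pattern}
Let $w$ be a nonempty reduced word with trimmed runs $u_1,\dots,u_k$. Among the subsequences of $w$ that lie in $L$ and begin with the same colour as $w$, exactly one word $w^*$ has largest weight. It satisfies $\kappa(w^*)=\kappa(w)$ and has $k$ long runs $\omega_1,\dots,\omega_k$. The occurrences of $w^*$ as a subsequence of $w$ consist of all free letters of $w$, together with an arbitrary occurrence of $\omega_t$ in $u_t$ for each $t$.
\end{lemm}
\begin{proof}
A greedy scan that crosses a long run with colours $S$ leaves it with exactly the colours $S$ in its current block. Hence deleting the shared letters of $w$ changes no opener. The resulting word $w^\circ$ is reduced, and its long runs are $u_1,\dots,u_k$.

Call a subsequence $\omega$ of $u_t$ \emph{admissible} if replacing $u_t$ by $\omega$ in $w^\circ$ gives a reduced word with the same first colour, in which $\omega$ is a long run that is disjoint from the others and has a core of at most four letters. Such a word exists: delete pairs of adjacent letters from the core. By the observation on scans, an admissible replacement does not affect the openers elsewhere, so we can make one in every $u_t$ at once. No new long core appears, by Lemma \ref{lem:cores}(1) and (2). The result lies in $L$ and has the same first three entries of weight as $w$.

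Conversely, take any occurrence in $w$ of a word $w'\in L$ with the same first colour. Then $\kappa(w')\leq\kappa(w)$. If equality holds, Lemma \ref{lem:cores}(3) shows that $w'$ has at most $k$ long runs. Suppose it has $k$. The letters of $w'$ taken from the $t$-th long run of $w$ form a block containing a long core, so they lie in the $t$-th long run of $w'$. The long runs of $w'$ are disjoint, so no shared letter is used. Moreover, free letters of $w'$ come from free letters of $w$. If their numbers agree, then $w'$ arises from $w^\circ$ by admissible replacements, and the occurrence has the stated form. The fourth entry of the weight now selects one admissible word for each $t$.
\end{proof}

\subsection{The automaton and its module}

A greedy scan only has to remember the set of colours in its current block. Decorate each position of a word with these sets for the two scans. Correctness of the decoration is a condition on adjacent positions and on the two ends. Membership in $L$, the long runs and the weight can then be read in windows of bounded length.

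Taking decorated windows as vertices, we obtain for each colour $l$ a finite directed graph with the following properties. It has an initial vertex without incoming edges, and a set of terminal vertices. The paths from the former to the latter correspond bijectively to the words in $L$ beginning with $l$, and every edge lies on such a path. Each edge reads one free letter or one whole long run, and all edges entering a vertex end with the same colour. Edges carry weights in $\Z^4$ that add up to the weight of the word. The first entry of the weight of an edge is the number of left openers it reads.

Replace every edge from $s$ to $s'$ that reads a long run $\omega=c_1\dots c_e$ by a \emph{route}
\[
s=s_0\xrightarrow{\,c_1\,}s_1\longrightarrow\cdots\xrightarrow{c_{e-2}}s_{e-2}\xrightarrow{c_{e-1}}\{\text{ten parallel vertices}\}\xrightarrow{\,c_e\,}s' .
\]
The first edge of the route carries the whole weight. Call the resulting graph $\mathcal A_l$. Each of its edges has one colour.

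We assemble copies of these graphs. Start from a root $*$ with $T(*)=\emptyset$. Given a vertex $s$ and a colour $l\notin T(s)$ that is not the colour entering $s$, attach a new copy of $\mathcal A_l$ with initial vertex $s$. Give the other vertices of this copy the set $T(s)\cup\{l\}$, and continue with them. The process stops at depth three with a finite graph $\mathcal G$. Consecutive edges of $\mathcal G$ have different colours. No directed cycle uses only two colours, because blocks of words in $L$ are bounded. Number the vertices $1,\dots,b$ so that the ten parallel vertices of each route are consecutive.

At the vertex $\beta$ place a two-dimensional space $C_\beta$ with operators $D_1,D_2,D_3$ satisfying
\[
D_i^2=\nu,\qquad D_iD_j+D_jD_i=2\tau_\beta\quad(i\neq j).
\]
They exist over a finite field $k_0\supseteq K$, because the corresponding ternary quadratic form has discriminant $(\nu-\tau_\beta)^2(\nu+2\tau_\beta)\neq0$. For an edge of colour $i$ from $\beta$ to $\beta'$, the maps $C_\beta\to C_{\beta'}$ that anticommute with $D_i$ form a two-dimensional space, which contains invertible maps. Put a generic such map on the edge, using two new indeterminates.

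Let $R$ be the polynomial ring over $k_0$ in all these indeterminates. Each indeterminate has the weight of its edge. We write $\deg$ for the degree given by the first entry of the weight. Let $T_i$ be the sum of the maps on the edges of colour $i$, and put
\[
\rho(x_i)=D_i+T_i\qquad\text{on}\quad\bigoplus_\beta C_\beta\otimes R=R^{2b}.
\]

\begin{lemm}\label{lem:rep}
This defines a representation $\rho\colon\Lt\to\GL_{2b}(R)$ in which $\F^\times$ acts by scalars. On $\Ut_S$ it comes from a representation of the algebra $\Ab_S$, and $\det\rho(a)=\prod_{\beta=1}^b\sigma^\beta(\Nrd a)$ for $a\in\Ab_S$.
\end{lemm}
\begin{proof}
We have $T_i^2=0$ and $D_iT_i=-T_iD_i$, so $\rho(x_i)^2=\nu$. The edges with colours in $S$ form an acyclic graph, so $\rho(A_S)$ is block triangular. The diagonal blocks of $\rho(z)$ are the distinct scalars $\tau_1,\dots,\tau_b$. Hence $\prod_\beta(\rho(z)-\tau_\beta)=0$, and $\rho$ factors through $\Ab_S$. The determinant is the product of those of the diagonal blocks.
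\end{proof}

The same formulas define a representation of $A_S$ on the fibres of a single route with colours in $S$.

\begin{lemm}\label{lem:route}
Consider a route from $s_0$ to $s'$ for the word $\omega$, and let $u$ be as in Lemma \ref{lem:aniso}. In the representation on the route, the $2\times2$ block of $u$ from $s_0$ to $s'$ has nonzero determinant.
\end{lemm}
\begin{proof}
It suffices to prove this for one specialization of the indeterminates in $\Kb$. Let $C$ and $C'$ be the fibres at $s_0$ and $s'$. Let $B=B^+\oplus B^-$ be the sum of the first five and the last five parallel fibres. These are $A_S$-modules through the operators $D_i$.

\smallskip\noindent\textbf{Step 1:} There are an $E_h$-linear map $X\colon C\to B$ and an $E_{h'}$-linear map $Y\colon B\to C'$ such that $YF_\omega X=0$ and $YuX$ is invertible.

By Lemma \ref{lem:aniso} there are primitive idempotents $\epsilon\in E_h\otimes\Kb$ and $\epsilon'\in E_{h'}\otimes\Kb$ such that $\epsilon'u\epsilon$ does not act on $B^+$ like an element of $\epsilon'(F_\omega\otimes\Kb)\epsilon$. The image of $A_S\otimes\Kb$ on $B^+$ is a product of five matrix algebras. Every functional on its $(\epsilon',\epsilon)$-corner has the form $a\mapsto Y^+aX^+$, with $X^+\colon\epsilon C\to\epsilon B^+$ and $Y^+\colon\epsilon'B^+\to\epsilon'C'$. Choose one that vanishes on $F_\omega$ and not on $u$.

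The automorphism $\sigma^5$ fixes $u$ and $F_\omega$, and carries the eigenvalues of $z$ on $B^+$ to those on $B^-$. Since $\nu$ is a non-square, it sends $\epsilon,\epsilon'$ to $1-\epsilon,1-\epsilon'$. So we also get maps $X^-,Y^-$ on $B^-$ for the opposite corner. Take $X=X^++X^-$ and $Y=Y^++Y^-$.

\smallskip\noindent\textbf{Step 2:} The route has a specialization in which the block of every $a\in A_S$ is $YaX$.

Put invertible maps on the first $e-2$ edges. This makes the sum $V$ of the fibres at $s_0,\dots,s_{e-2}$ an $A_S$-module. Consider
\[
I=A_S\otimes_{E_h}C=\bigoplus_{t\geq0}I_t,\qquad I_t=x_{c_t}\cdots x_{c_1}\otimes C,
\]
where $c_1,c_2,\dots$ continues to alternate. The inclusion of $C$ and the map $X$ extend to module maps $\pi_V\colon I\to V$ and $\pi_B\colon I\to B$. By triangularity, $\pi_V$ maps $I_{\leq t}$ isomorphically onto the sum of the fibres at $s_0,\dots,s_t$ for $t\leq e-2$. Decompose the module $V\oplus B\oplus C'$, as a vector space, into
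\[
V'=\{(\pi_Vy,\pi_By,0)\mid y\in I_{\leq e-2}\},\qquad B'=\{(0,y,-Yy)\mid y\in B\},\qquad C',
\]
and identify $V'$ and $B'$ with $V$ and $B$ by projection.

In this decomposition the generators are block triangular with the original diagonal blocks. Since $YF_\omega X=0$, the map $Y$ vanishes on $\pi_B(I_{\leq e-1})$, so the blocks from $V'$ to $C'$ are zero. A block from $V'$ to $B'$ arises only when a generator leaves $I_{\leq e-2}$. This happens only for the colour $c_{e-1}$ and the fibre at $s_{e-2}$. The block of $x_c$ from $B'$ to $C'$ is $Yx_c-x_cY$, which vanishes unless $c=c_e$. These blocks anticommute with $D_c$ because $x_c^2=\nu$. So we have a specialization of the route.

Finally let $v\in C$. Then $a(v,Xv,0)=(av,aXv,0)$. Subtracting its $V'$-component leaves $(0,aXv-\pi_By,0)$ with $y\in I_{\leq e-2}$. The $C'$-component of this vector is $YaXv$.
\end{proof}

\subsection{Faithfulness and growth of degrees}

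Fix a nonzero vector $v$ in the fibre at the root. Let $V_S$ be the $K$-span of $\rho(A_S)v$.

\begin{theo}\label{thm:degree}
The representation $\rho$ induces an injective homomorphism $\Lambda\to\PGL_{2b}(\operatorname{Frac}R)$. Moreover, if $g$ is a geodesic word in $\Lambda$ with colour word $w$, and $0\neq y\in V_S$, then
\begin{equation}\label{eq:degree}
\kappa(w)-1\leq\deg\bigl(\rho(g)y\bigr)\leq\kappa(w)+6 .
\end{equation}
\end{theo}
\begin{proof}
Expand the product of the operators $\rho(a+x_i)=(a+D_i)+T_i$. A block of $\rho(g)$ is a sum over paths in $\mathcal G$ and over occurrences of their colour words as subsequences of $w$.

Let $w$ begin with $l$, and consider only paths inside one copy of $\mathcal A_l$. Let $f$ be the terminal vertex reached by the word $w^*$ of Lemma \ref{lem:pattern}. In the block from the initial vertex to $f$, the part of largest weight comes from the occurrences of $w^*$. By Lemma \ref{lem:pattern} it is a product of three kinds of $2\times2$ matrices:
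\begin{itemize}
\item a generic edge map for each free letter of $w$;
\item a matrix $a+D_i$ for each shared letter;
\item the block of $u_t$ along the route for $\omega_t$, for each trimmed run $u_t$.
\end{itemize}
Each trimmed run is geodesic in its vertex group, so Lemma \ref{lem:route} applies. Thus all factors have nonzero determinant, and their product is homogeneous of degree $\kappa(w)$. Taking the copy attached at the root shows that $\rho(g)$ is not scalar. This proves injectivity.

For the lower bound in \eqref{eq:degree}, absorb into $y$ the initial letters of $w$ with colours in $S$. This lowers $\kappa(w)$ by at most one. We may then assume that $w$ begins with $l\notin S$, and must show $\deg(\rho(g)y)\geq\kappa(w)$. Choose a vertex $s$ at which $y$ has a term of smallest ordinary total degree, and let $y_s$ be the part of that degree at $s$. The vertex $s$ is reached from the root using only colours in $S$. So a copy of $\mathcal A_l$ is attached at $s$, and $y$ involves none of its indeterminates and none of its other vertices. Consider the component of $\rho(g)y$ at the vertex $f$ of this copy. Take its part of smallest total degree in the indeterminates outside the copy. Only paths that start at $s$ and stay in the copy contribute, and they act on $y_s$. By the previous paragraph the result has degree at least $\kappa(w)$.

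For the upper bound, consider a path reading a subsequence of $w$. It passes through at most three copies, and the values of $\kappa$ on the three parts add up to at most $\kappa(w)+2$. A part with $\kappa=k$ reads at most $k$ left openers, and an unfinished route adds at most one to its degree. So the entries of $\rho(g)$ have degree at most $\kappa(w)+5$. The vector $y$ adds one block to $w$.
\end{proof}

\subsection{Finite quotients}

We call the elements of $\Lambda$ \emph{chambers} and the cosets $gU_i$ \emph{panels}. Let $X$ be the bipartite incidence graph of chambers and panels. A \emph{gallery} is a path between chambers. Its length is the number of panels it crosses, so the distance between chambers is the word metric. A \emph{link} is the subgraph formed by the chambers of a coset $gU_S$ and their panels with colours in $S$. By Lemma \ref{lem:rep} the group $U_S$ embeds in $\Lambda$, so a link is a subdivided copy of the coset graph.

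Factor the sequence of colours of a geodesic gallery $p$ greedily from its start. The $t$-th block of $p$ lies in a link $h_tU_{S_t}$, where $h_t$ is its first chamber. We call these \emph{the links of $p$}, and put $V_t=\rho(h_t)V_{S_t}$. For each residue class modulo $8$, the sum of the $V_t$ with $t$ in that class is direct. Indeed, after translating $p$ to start at $1$, the nonzero vectors of $V_t$ have degree in $[t-2,t+5]$ by \eqref{eq:degree}.

\begin{lemm}\label{lem:special}
There is $C_0$ such that for each $n\geq1$ there is a specialization $\rho_n\colon\Lt\to\GL_{2b}(F_n)$ of $\rho$, over a finite field with $|F_n|\leq e^{C_0n}$, with the following properties.
\begin{enumerate}
\item No nontrivial element of $\Lambda$ of length at most $3n$ becomes scalar.
\item For every geodesic gallery of length at most $n$, specialization is injective on each of the eight sums $\bigoplus V_t$.
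\end{enumerate}
\end{lemm}
\begin{proof}
It is enough to consider galleries starting at $1$. There are $e^{O(n)}$ of them, and each sum has $e^{O(n)}$ elements. So both conditions hold as soon as $e^{O(n)}$ nonzero polynomials of total degree $O(n)$ do not vanish. Their product has a non-root in any extension of $k_0$ with more elements than its degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $r\geq g$, and take for $q$ a large power of $p$. Lemmas \ref{lem:girth} and \ref{lem:gap} give (1). The links have girth at least $2r\geq8$. So the triangle of groups is developable, and $\Lambda$ is infinite and acts properly and cocompactly on a $\mathrm{CAT}(-1)$ complex of dimension two \cite[Chapter II.12]{BH}. Together with (F1) this gives (2). Theorem \ref{thm:degree} and the adjoint representation give (3), and Lemma \ref{lem:special} gives (4).
\end{proof}

The group $\Lambda$ is virtually torsion-free of cohomological dimension two. In particular it is not commensurable with a uniform lattice in $\mathrm{Sp}(n,1)$ or $F_4^{-20}$.

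\section{Labellings}\label{sec:labels}

\subsection{The global code}

Put $n_0=10\delta$, $N_0=\ker\rho_{n_0}$ and $X_0=N_0\backslash X$. For $n\geq n_0$ let $\pi=(\rho_{n_0},\rho_n)$ and $N=\ker\pi$. These kernels meet $\F^\times$ trivially, and we view them as subgroups of $\Lambda$. A nontrivial element of $N$ moves every chamber by more than $3n$.

Regard $\mathcal E=M_{2b}(F_{n_0}\times F_n)$ as a $K$-vector space. Let $\Phi$ be the set of maps $\lambda+\sigma\circ\lambda'$, where $\lambda,\lambda'\colon\mathcal E\to K$ are $K$-linear. The \emph{global code} $\mathcal C$ is the $K$-span of the maps
\begin{equation}\label{eq:product}
\mathcal E^d\to K,\qquad(y_1,\dots,y_d)\longmapsto\prod_{s=1}^d\sigma^{(s-1)(b+1)}\bigl(\phi_s(y_s)\bigr),\qquad\phi_s\in\Phi .
\end{equation}
The map $c\otimes a\mapsto(c\,\sigma^\beta(a))_\beta$ identifies $K\otimes_\F\Ab_S$ with $\prod_{\beta\bmod r}M_2(K)$. Under $\pi$, the factors $\beta=1,\dots,b$ act faithfully and the others act as zero. Consequently, for $\xi\in\mathcal C$ and $g\in\Lt$,
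\begin{equation}\label{eq:local}
(a_1,\dots,a_d)\longmapsto\xi\bigl(\pi(g)\pi(a_1),\dots,\pi(g)\pi(a_d)\bigr)\quad\text{belongs to }\mathcal Z_S .
\end{equation}

\begin{lemm}\label{lem:separate}
If $g\in\Lt$ and $\pi(g)\notin\pi(\Ut_S)$, then some $\phi\in\Phi$ vanishes on $\pi(\Ab_S)$ and not at $\pi(g)$.
\end{lemm}
\begin{proof}
The elements of $\Phi$ are the $K$-linear functionals of the pair $(y,\sigma(y))$. If the claim fails, there are $c_k\in K$ and $a_k\in\Ab_S$ with
\[
\pi(g)=\sum_kc_k\pi(a_k)=\sum_k\sigma^{-1}(c_k)\pi(a_k).
\]
Put $\alpha_\beta=\sum_kc_k\sigma^\beta(a_k)$. The second equality says that $\alpha_\beta=\sigma^{-1}(\alpha_{\beta+1})$ for $1\leq\beta\leq b$. So there is $a\in\Ab_S$ with $\alpha_\beta=\sigma^\beta(a)$ for these $\beta$, and $\pi(g)=\pi(a)$.

The determinant of $\rho(g)$ lies in $\F^\times$. By Lemma \ref{lem:rep}, $\prod_{\beta=1}^b\sigma^\beta(\Nrd a)$ is therefore nonzero and fixed by $\sigma$. Hence $\Nrd a$ is nonzero and fixed by $\sigma^b$. Since $r$ is a prime larger than $b$, we get $a\in\Ut_S$, a contradiction.
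\end{proof}

\begin{lemm}\label{lem:isolate}
Let $p,p'$ be geodesic galleries of length at most $n$, and let $x\in\Lt$. There is $\xi_x\in\mathcal C$ with $\xi_x(\pi(x),\dots,\pi(x))\neq0$ that vanishes on $(\pi(h)\pi(\Ab_S))^d$ for every link $hU_S$ of $p$ or $p'$ containing no $N$-translate of the chamber $x$.
\end{lemm}
\begin{proof}
Consider one of the two galleries and one residue class modulo $8$. The specialized spaces $V_t$ in this class are independent, and $\pi(x)v\neq0$. Hence some $K$-linear functional is nonzero at $\pi(x)v$ and vanishes on all these spaces, with at most one exception. Composing it with $y\mapsto yv$ gives an element of $\Phi$.

If the exceptional link contains no translate of $x$, Lemma \ref{lem:separate} gives a second element of $\Phi$ that vanishes on it and not at $\pi(x)$. Otherwise repeat the first element. In total we have $2\cdot8\cdot2=d$ elements of $\Phi$. Let $\xi_x$ be their product \eqref{eq:product}.
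\end{proof}

\subsection{The target group}

For each panel $P$ choose $g_P\in\Lt$ representing a chamber of $P$, equivariantly under $N_0$. Let $m\geq1$ be an integer, to be fixed later. A \emph{label} on a panel of colour $i$ is an $\F$-multilinear map $E_i^d\to K^m$. A \emph{scalar label} is such a map with values in $K$.

Define a finite graph $Y$ over $X_0$ as follows. Its vertices are the chambers of $X_0$ and the pairs $(P,\alpha)$, where $P$ is a panel of $X_0$ and $\alpha$ is a label on it. The vertex $(P,\alpha)$ is joined to the chambers of $P$.

Every link $gU_S$ embeds in $X_0$. Given $\zeta\in\mathcal Z_S\otimes K^m$, we label each of its panels $P$ by
\[
(a_1,\dots,a_d)\longmapsto\zeta(g^{-1}g_Pa_1,\dots,g^{-1}g_Pa_d).
\]
This lifts the link to a subgraph of $Y$. These subgraphs are our relators. Let $\Gamma_0$ be the quotient of $\pi_1(Y)$ by all loops in relators. After choosing a maximal tree, every path in $Y$ defines an element of $\Gamma_0$. We generate $\Gamma_0$ and its quotients by the galleries of length one in $Y$.

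A codeword $\xi\in\mathcal C\otimes K^m$ labels every panel $P$ of $X$ by
\[
(a_1,\dots,a_d)\longmapsto\xi\bigl(\pi(g_P)\pi(a_1),\dots,\pi(g_P)\pi(a_d)\bigr).
\]
We get an $N$-invariant map $X\to Y$, which sends links to relators by \eqref{eq:local}. Write $w_\xi(p)\in\Gamma_0$ for the element read along a gallery $p$. By the presentation of $\Lambda$, it depends only on the ends of $p$. Reading from $1$ to $x$ defines a $1$-Lipschitz map
\begin{equation}\label{eq:f}
f_\xi\colon\Lambda\to\Gamma_0,\qquad f_\xi(gx)=f_\xi(g)f_\xi(x)\quad(g\in N,\ x\in\Lambda).
\end{equation}
In particular $f_\xi$ restricts to a homomorphism on $N$.

\begin{prop}\label{prop:Gamma0}
The group $\Gamma_0$ is hyperbolic. Let $\gamma$ be a geodesic gallery in $X_0$ and $Y_\gamma$ its preimage in $Y$. Then $\pi_1(Y_\gamma)$ embeds in $\Gamma_0$ as a quasiconvex malnormal subgroup.
\end{prop}
\begin{proof}
A reduced path common to two different links of $X_0$ has at most two edges. By Lemma \ref{lem:mds}, a reduced path common to two relators over the same link has fewer than $4D+4$ edges. By Lemma \ref{lem:girth}, a cycle in a relator has at least $4r\geq400D$ edges. So (F2) applies.

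We claim that a closed path that is trivial in $\Gamma_0$, and has all but $k$ of its edges in $Y_\gamma$, bounds a diagram with at most $2k$ faces. Take a diagram as in (F2), and a face whose boundary contains none of the $k$ exceptional edges. Its boundary projects to a simple cycle in $X_0$, and its exterior edges project to distinct edges of $\gamma$. The shortest subpath of $\gamma$ containing these edges is a geodesic with both ends on the cycle. So it is at most half as long as the cycle. At least half of the boundary of the face is therefore interior, and the face has at least twelve interior arcs. By Euler's formula, the average number of interior arcs of a face is at most six. Hence such faces make up at most half of all faces, and the claim follows.

If $\gamma$ is a single chamber, the claim is a linear isoperimetric inequality, so $\Gamma_0$ is hyperbolic. For $k=0$ it says that $H=\pi_1(Y_\gamma)$ injects.

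Let a reduced path $\alpha$ in $Y_\gamma$ be part of the boundary of a diagram. By injectivity, no edge of $\alpha$ is glued to another edge of $\alpha$. So if $\alpha$ is homotopic, modulo the relators, to a path with $k$ edges, then $\alpha$ has $O(k)$ edges. Thus $H$ is undistorted, and hence quasiconvex.

Finally let a loop $\beta$ conjugate a nontrivial element of $H$ into $H$. Taking powers, we get arbitrarily long reduced loops $\alpha,\alpha'$ in $Y_\gamma$ with $\beta\alpha\beta^{-1}\alpha'^{-1}=1$ in $\Gamma_0$. The number of faces in the diagrams stays bounded. So eventually an edge of $\alpha$ is glued to an edge of $\alpha'$. This expresses $\beta$ as a loop in $Y_\gamma$.
\end{proof}

\subsection{Theta subgroups}

Gromov's induction needs a spectral bound that is uniform over all the quotients constructed. We obtain it from a fixed family of free subgroups, which will be kept peripheral.

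Let $\mathcal I$ be the finite set of triples $(\gamma,\eta,\iota)$ of the following kind: $\gamma$ is a geodesic gallery in $X_0$ of length between $1$ and $2\delta$, $\eta$ assigns scalar labels to its panels and is nonzero on the first and the last, and $\iota\in\{1,2\}$. The set $\mathcal I$ does not depend on $m$. We take $m=m_0|\mathcal I|$ and write $K^m=\bigoplus_{t\in\mathcal I}W_t$ with $\dim W_t=m_0$.

Let $t=(\gamma,\eta,\iota)$, and let $\alpha$ be any labelling of $\gamma$. The lifts of $\gamma$ with labels $\alpha+\eta\otimes a$, for $a\in W_t$, have common ends. Their first edges are distinct, and so are their last edges. They therefore form a theta graph immersed in $Y_\gamma$. Its fundamental group is a \emph{theta subgroup of type $t$}. There is one for each coset $\alpha+\eta\otimes W_t$. If $g_a\in\Gamma_0$ is read along the lift indexed by $a$, the elements $g_ag_0^{-1}$ with $a\neq0$ form a free basis.

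\begin{lemm}\label{lem:theta}
The theta subgroups form a finite almost malnormal family of quasiconvex subgroups of $\Gamma_0$.
\end{lemm}
\begin{proof}
They are finitely generated subgroups of the free groups $\pi_1(Y_\gamma)$, so they are quasiconvex by Proposition \ref{prop:Gamma0}.

The projection $K^m\to W_t$ acts on labels and sends relators to relators, so it induces an endomorphism of $\Gamma_0$. This endomorphism maps each theta subgroup of type $t$ isomorphically onto a conjugate of a theta subgroup, and it kills those of the other types. Hence conjugates of theta subgroups of different types intersect trivially.

For a fixed type we may work in $\pi_1(Y_\gamma)$, by malnormality. A cyclically reduced loop in a theta graph projects to a path that runs back and forth along the whole of $\gamma$. Any one of these traversals determines the theta graph and the position in it. So such a loop in $Y_\gamma$ lifts in at most one way to the disjoint union of the theta graphs of this type. This is the required malnormality.
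\end{proof}

\section{Embedding the box space}\label{sec:random}

\begin{defi}
A quotient $\Gamma'$ of $\Gamma_0$ is \emph{good} if it is hyperbolic and the theta subgroups embed in it as an almost malnormal family of quasiconvex subgroups.
\end{defi}

By Section \ref{sec:labels}, the group $\Gamma_0$ is good. In this section $\xi$ is uniformly distributed in $\mathcal C\otimes K^m$. We write $w$ and $f$ for $w_\xi$ and $f_\xi$ followed by the map to a good quotient $\Gamma'$.

\subsection{A probability estimate}

Let $Q$ be one plus the number of galleries of length one in $Y$. A ball of radius $\varrho$ in $\Gamma'$ has at most $Q^\varrho$ elements. Put $\theta=2|K|^{-m_0/2}$. Both $\log Q$ and $-\log\theta$ grow linearly in $m_0$. So there is $c\in(0,1)$, \emph{independent of $m_0$}, with $\theta^{1/(3\delta)}\leq Q^{-c}$.

We say that two galleries are \emph{far} if their images in $N\backslash X$ are at distance more than $\delta$.

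\begin{lemm}\label{lem:prob}
Let $H\subseteq\Gamma'$ be trivial, a theta subgroup, or the centralizer of a nontrivial element. Let $p$ be a geodesic gallery of length $\ell\leq n$. Then
\[
\mathbb P\bigl(w(p)\in gHg'\bigr)\leq Q^{-c\ell}\qquad(g,g'\in\Gamma').
\]
This remains true if $g$ and $g'$ depend on the labels of a geodesic gallery $p'$ of length at most $n$ that is far from $p$.
\end{lemm}
\begin{proof}
We may assume $\ell\geq1$. Choose chambers $y_1,\dots,y_k$ on $p$ at spacing $2\delta+1$, with $k\geq\ell/(3\delta)$. Let $\xi_s\in\mathcal C$ be given by Lemma \ref{lem:isolate} for $y_s$. It vanishes along $p'$, and its label is nonzero on the panels of $p$ at $y_s$. A link of $p$ contains no $N$-translate of $y_s$ other than $y_s$ itself. Hence, along $p$, the codeword $\xi_s$ is supported within distance $\delta$ of $y_s$. The subgalleries running from the first to the last nonzero label of $\xi_s$ are therefore disjoint for different $s$. Each one, with these scalar labels, gives two types in $\mathcal I$ that differ only in $\iota$. Choose one of them, $t_s$, that is not the type of $H$ if $H$ is a theta subgroup.

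The law of $\xi$ is unchanged if we add $\sum_s\xi_s\otimes a_s$, with independent uniform $a_s\in W_{t_s}$. Condition on $\xi$. Then $g$ and $g'$ are fixed, and $w(p)$ is a product of $k$ independent random elements, interlaced with fixed ones. The $s$-th of these is uniformly distributed over the paths of a theta graph of type $t_s$. Let $\Theta_s$ be its theta subgroup. The conditional probability is a matrix coefficient of the corresponding product of averaging operators on $\ell^2(\Gamma'/H)$.

The stabilizers of $\Theta_s$ on $\Gamma'/H$ are cyclic. If $H$ is trivial or a theta subgroup, they are trivial, because $\Gamma'$ is good. Suppose a nontrivial element of $\Theta_s$ commutes with some $h\neq1$. Then $h\in\Theta_s$ by almost malnormality, and its centralizer in the free group $\Theta_s$ is cyclic. By (F5) each of the $k$ operators has norm at most $\theta$, and $\theta^k\leq Q^{-c\ell}$.
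\end{proof}

\subsection{The inductive step}

\begin{theo}\label{thm:step}
If $m_0$ is large enough, the following holds for every good quotient $\Gamma'$. For all large $n$ there is $\xi$ such that $f\colon N\to\Gamma'$ is injective, $f(N)$ is quasiconvex, and $f(N)$ together with the theta subgroups is an almost malnormal family.
\end{theo}
\begin{proof}
Let $M=M(c)$ be as in (F3). Let $\varepsilon>0$ be small in terms of $c$ only, and put $u=\varepsilon n$. Below, $O(u)$ denotes a quantity bounded by $u$ times a constant depending only on $c$. We choose $\varepsilon$ so that the finitely many such quantities that occur are smaller than $n$.

By Lemma \ref{lem:special}, the graph $N\backslash X$ has at most $e^{C_1n}$ pairs of galleries of length at most $n$, with $C_1$ independent of $m_0$ and $n$. Fix $m_0$ such that $e^{C_1}\leq Q^\varepsilon$. None of these choices depends on $\Gamma'$. Now take $n$ so large that $u$ is much larger than $\delta$ and than the constants of hyperbolicity and quasiconvexity of $\Gamma'$.

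\smallskip\noindent\textbf{Step 1: choice of $\xi$.} Let $B(\varrho)$ be the ball of radius $\varrho$ in $\Gamma'$, and put $\varrho(\ell)=c\ell/2-u$. There is $\xi$ such that every geodesic gallery $p$ of length $\ell\leq n$ satisfies the following, with $B=B(\varrho(\ell))$.
\begin{enumerate}
\item[(a)] $|w(p)|\geq c\ell-2u$.
\item[(b)] $w(p)\notin Bw(p')B$ for every geodesic gallery $p'$ of length at most $n$ that is far from $p$.
\item[(c)] $w(p)\notin B\Theta B$ for every theta subgroup $\Theta$.
\item[(d)] There are no nontrivial $h,h'\in B$ with $h\,w(p)=w(p)\,h'$.
\end{enumerate}
Indeed, by Lemma \ref{lem:prob}, each condition fails for given $p$, $p'$, $\Theta$ with probability at most $Q^{2\varrho(\ell)-c\ell}=Q^{-2u}$. For (d) we use that, for fixed $h$ and $h'$, the solutions lie in one coset of the centralizer of $h$. There are at most $Q^u$ pairs of galleries in $N\backslash X$, so the total probability of failure tends to zero.

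\smallskip\noindent\textbf{Step 2: injectivity and quasiconvexity.} Divide both metrics by $u$ and apply (F3), using (a). We obtain
\begin{equation}\label{eq:qi}
d(x,y)\leq M\,d(f(x),f(y))+M^2u\qquad(x,y\in\Lambda),
\end{equation}
and the image of every geodesic gallery is within Hausdorff distance $Mu$ of a geodesic. Nontrivial elements of $N$ have length more than $n>M^2u$. So $f$ is injective on $N$, and $f(N)$ is quasiconvex.

\smallskip\noindent\textbf{Step 3: theta subgroups.} Put $\ell_1=\lceil8Mu/c\rceil=O(u)$, so that $\varrho(\ell_1)\geq3Mu$. Suppose $f(N)\cap g\Theta g^{-1}$ is infinite. Then there are arbitrarily long geodesic galleries whose images have both ends within $|g|$ of $g\Theta$. By thinness of quadrilaterals, their middle parts are mapped within $3Mu$ of $g\Theta$. A subgallery of length $\ell_1$ then violates (c).

\smallskip\noindent\textbf{Step 4: conjugates of $f(N)$.} Suppose $f(N)\cap gf(N)g^{-1}$ is infinite. As in Step 3, there is a geodesic gallery $p_0$ of length more than $n$ such that every chamber $x$ on it has a partner $x'\in\Lambda$ with
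\[
d(f(x),gf(x'))\leq3Mu .
\]
By \eqref{eq:qi}, we have $d(x',y')\leq M(d(x,y)+7Mu)$ for $x,y$ on $p_0$.

Given $x$, choose $y$ on $p_0$ at distance $\ell_1$ from it. By (b), the subgallery from $x$ to $y$ is not far from a geodesic gallery between $x'$ and $y'$. Both have length $O(u)$. Hence there is $k_x\in N$ with $d(x,k_xx')\leq\ell_2$, where $\ell_2=O(u)$. By \eqref{eq:f}, the element $gf(k_x)^{-1}$ moves the point $f(x)$ by at most $3Mu+\ell_2$.

Choose an integer $\ell_3=O(u)$ with $\varrho(\ell_3)\geq3Mu+\ell_2$, and take $x,y$ on $p_0$ at distance $\ell_3$. Then
\[
d(k_xx',k_yx')\leq2\ell_2+\ell_3+d(x',y')=O(u)<n,
\]
so $k_x=k_y$. Put $g_1=gf(k_x)^{-1}$. The elements $h=f(x)^{-1}g_1f(x)$ and $h'=f(y)^{-1}g_1f(y)$ lie in $B(\varrho(\ell_3))$. They satisfy $h\,w(p)=w(p)\,h'$ for the subgallery $p$ from $x$ to $y$. By (d) we get $g_1=1$, so $g\in f(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
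Fix $m_0$ as in Theorem \ref{thm:step}. We construct good quotients $\Gamma_0\to\Gamma_1\to\cdots$. Given $\Gamma_{k-1}$, let $N_k$ and $\xi_k$ be provided by Theorem \ref{thm:step}. Since $\Lambda$ is infinite and residually finite, there is a normal subgroup $N_k'$ of finite index in $\Lambda$ such that:
\begin{itemize}
\item $N_k'$ is contained in $N_k$ and in all the previous $N_j'$;
\item $N_k'$ contains no nontrivial element of length at most $k$;
\item $\psi([\Lambda:N_k'])\geq[\Lambda:N_k]$;
\item (F4) applies to $f_{\xi_k}(N_k')\subseteq f_{\xi_k}(N_k)$ and the theta subgroups of $\Gamma_{k-1}$, where $\Omega$ is the union of the images of the finite groups $N_j/N_j'$ for $1\leq j<k$.
\end{itemize}
Let $\Gamma_k$ be the quotient of $\Gamma_{k-1}$ by the normal closure of $f_{\xi_k}(N_k')$. By (F4) it is good, and $N_j/N_j'$ injects into it for all $1\leq j\leq k$.

Let $\Gamma=\varinjlim\Gamma_k$ and $X_k=\Lambda/N_k'$ for $k\geq1$. By \eqref{eq:f}, the map $f_{\xi_k}$ descends to a $1$-Lipschitz map $f_k\colon X_k\to\Gamma$. It is equivariant for the finite group $N_k/N_k'$, which embeds in $\Gamma$ and so acts freely on it. Hence a fibre of $f_k$ meets each orbit of this group at most once. There are $[\Lambda:N_k]\leq\psi(|X_k|)$ orbits.
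\end{proof}

\section{Applications}\label{sec:app}

\subsection{Ghosts in the maximal Roe algebra}

Let $\mathcal H$ be a separable infinite-dimensional Hilbert space. Consider the $*$-algebra of bounded operators on $\ell^2(\Gamma)\otimes\mathcal H$ that have finite propagation and compact matrix entries. Its norm closure is the Roe algebra $C^*(|\Gamma|)$, and its enveloping $C^*$-algebra is $C^*_{\max}(|\Gamma|)$. An operator is a \emph{ghost} if its matrix entries tend to zero at infinity. For an expander of large girth, the spectral gap that defines its ghost projection is lost in the maximal completion \cite{WY2}. In our groups it survives.

\begin{coro}
There is a finitely generated group $\Gamma$ and a projection in $C^*_{\max}(|\Gamma|)$ whose image in $C^*(|\Gamma|)$ is a non-compact ghost.
\end{coro}
\begin{proof}
Apply Theorem \ref{thm:A} with $\psi(t)=\sqrt t$. The group $\Gamma$ is infinite, so after left translations the sets $f_k(X_k)$ are disjoint. Put $\mathcal H=\ell^2(\bigsqcup_kX_k)$, and define an isometry $J\colon\mathcal H\to\ell^2(\Gamma)\otimes\mathcal H$ by $J\delta_x=\delta_{f_k(x)}\otimes\delta_x$ for $x\in X_k$.

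The group $\Lambda$ acts on $\mathcal H$ by right translations. Conjugated by $J$, these operators have finite propagation and entries of finite rank. We obtain a $*$-homomorphism $C^*_{\max}(\Lambda)\to C^*_{\max}(|\Gamma|)$, and we take the image of the Kazhdan projection. In $C^*(|\Gamma|)$ it is the projection onto the image under $J$ of the functions that are constant on each $X_k$. It has infinite rank. Its entries over $f_k(X_k)$ have norm at most $|X_k|^{-1/2}$, and all other entries vanish.
\end{proof}

\subsection{Hyperbolic high-dimensional expanders}

Ramanujan complexes \cite{LSV} have large injectivity radius, but their universal covers contain flats. The coset complexes of \cite{KO,CCKW} can have negatively curved links, but they do not come with an injectivity radius tending to infinity. Theorem \ref{thm:B} gives both properties at once.

\begin{coro}
For all $g\in\N$ and $\varepsilon>0$ there is an infinite family of finite connected two-dimensional simplicial complexes of bounded degree with the following properties. Their links have girth at least $g$ and normalized second eigenvalue at most $\varepsilon$. They have a common $\mathrm{CAT}(-1)$ universal cover. Their injectivity radius is at least a constant multiple of the logarithm of their size.
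\end{coro}
\begin{proof}
Divide the development of the triangle of groups by $\ker\rho_n$, for large $n$. By Lemma \ref{lem:special} the quotient has $e^{O(n)}$ triangles. The development is quasi-isometric to $\Lambda$, and the kernel is normal, so its nontrivial elements move every point by at least a constant multiple of $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} C.~A. Akemann and P.~A. Ostrand, \emph{Computing norms in group $C^*$-algebras}, Amer. J. Math. \textbf{98} (1976), 1015--1047.

\bibitem{AFS} V.~Alekseev and M.~Finn-Sell, \emph{Controlled analytic properties and the Baum--Connes conjecture}, arXiv:2611.36244, 2026.

\bibitem{AD} G.~Arzhantseva and T.~Delzant, \emph{Examples of random groups}, preprint, 2008.

\bibitem{BGW} P.~Baum, E.~Guentner, and R.~Willett, \emph{Expanders, exact crossed products, and the Baum--Connes conjecture}, Ann. $K$-Theory \textbf{1} (2016), 155--208.

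\bibitem{BP} C.~B\"onicke and V.~Proietti, \emph{Categorical approach to the Baum--Connes conjecture for \'etale groupoids}, arXiv:2202.08067, 2022.

\bibitem{Bow} B.~H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CCKW} P.-E. Caprace, M.~Conder, M.~Kaluba, and S.~Witzel, \emph{Hyperbolic generalized triangle groups, property (T) and finite simple quotients}, J. Lond. Math. Soc. (2) \textbf{106} (2022), 3577--3637.

\bibitem{Coh} P.~M. Cohn, \emph{On the free product of associative rings. II. The case of (skew) fields}, Math. Z. \textbf{73} (1960), 433--456.

\bibitem{CDP} M.~Coornaert, T.~Delzant, and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math., vol. 1441, Springer, 1990.

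\bibitem{Cou} R.~Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. \textbf{24} (2014), 251--345.

\bibitem{DLZ} I.~Dinur, S.~Liu, and R.~Y. Zhang, \emph{New codes on high dimensional expanders}, arXiv:2308.15563, 2023.

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and of their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem{ER} P.~Etingof and E.~Rains, \emph{New deformations of group algebras of Coxeter groups}, Int. Math. Res. Not. (2005), no.~10, 635--646.

\bibitem{Gro} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem{Gru} D.~Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2051--2078.

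\bibitem{HLS} N.~Higson, V.~Lafforgue, and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{Kap} M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. \textbf{9} (2005), 1915--1951.

\bibitem{KO} T.~Kaufman and I.~Oppenheim, \emph{Construction of new local spectral high dimensional expanders}, Proceedings of STOC 2018, 773--786.

\bibitem{LMW} A.~Lubotzky, J.~F. Manning, and H.~Wilton, \emph{Generalized triangle groups, expanders, and a question of Agol and Wise}, Comment. Math. Helv. \textbf{94} (2019), 53--66.

\bibitem{LSV} A.~Lubotzky, B.~Samuels, and U.~Vishne, \emph{Ramanujan complexes of type $\tilde A_d$}, Israel J. Math. \textbf{149} (2005), 267--299.

\bibitem{Mar} G.~A. Margulis, \emph{Explicit constructions of graphs without short cycles and low density codes}, Combinatorica \textbf{2} (1982), 71--78.

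\bibitem{Mor} M.~Morgenstern, \emph{Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$}, J. Combin. Theory Ser. B \textbf{62} (1994), 44--62.

\bibitem{OA1} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, github.com/openai/math.

\bibitem{Osa} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Osi} D.~V. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007), 295--326.

\bibitem{SX} P.~Sarnak and X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem{Sha} P.~B. Shalen, \emph{Linear representations of certain amalgamated products}, J. Pure Appl. Algebra \textbf{15} (1979), 187--197.

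\bibitem{WY2} R.~Willett and G.~Yu, \emph{Higher index theory for certain expanders and Gromov monster groups, II}, Adv. Math. \textbf{229} (2012), 1762--1803.

\bibitem{WYT} R.~Willett and G.~Yu, \emph{Geometric property (T)}, Chinese Ann. Math. Ser. B \textbf{35} (2014), 761--800.

\bibitem{Wis} D.~T. Wise, \emph{The residual finiteness of negatively curved polygons of finite groups}, Invent. Math. \textbf{149} (2002), 579--617.

\end{thebibliography}
\end{document}
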